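\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Poisson metrics and collapsing $K3$ surfaces]{Poisson metrics and stable bundles on collapsing $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{abstract}
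Let $X_k\to\mathbb{P}^1$ be Ricci-flat $K3$ surfaces which collapse along a torus fibration, as they do in the large complex structure limit. We prove that a harmonic $SL_r$-bundle on the punctured base is a limit of instantons of bounded charge on the compact surfaces $X_k$ if and only if the characteristic polynomial of its Higgs field is meromorphic. The instantons can be taken irreducible. In particular, every polystable parabolic flat bundle gives rise to stable bundles on $X_k$ whose Hermitian-Yang-Mills connections converge to the trace-free part of its Poisson metric. This answers a question of Collins-Jacob-Yau. We also realize, as a limit of instantons, every irreducible local system on a smooth, simply branched special Lagrangian multisection of the mirror.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior of stable vector bundles on a $K3$ surface as the surface approaches a large complex structure limit. Fix a Ricci-flat K\"ahler metric on a $K3$ surface $X$, and let $E\to X$ be a holomorphic bundle with trivial determinant. By the theorem of Donaldson \cite{Don1} and Uhlenbeck-Yau \cite{UY}, $E$ is polystable exactly when it carries a Hermitian-Yang-Mills connection $A$. In this dimension the equation reads
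\[
F_A^+=0,
\]
and we call a solution an \emph{instanton}. Its energy is $8\pi^2$ times the \emph{charge} $c_2(E)$.

Near a large complex structure limit, $X$ has a special Lagrangian torus fibration $f:X\to B=\mathbb{P}^1$, and the mirror $\check X$ is the dual fibration \cite{SYZ}. After a hyperk\"ahler rotation $f$ is an elliptic fibration, and Gross-Wilson \cite{GW} showed that the Ricci-flat metric collapses to the base. Vafa \cite{V} proposed that stable bundles on $X$ are mirror to special Lagrangians in $\check X$ carrying flat bundles. Fukaya \cite{Fuk} conjectured that this correspondence is realized by the limits of instantons as the fibers shrink.

Collins-Jacob-Yau \cite{CJY} studied the case of the zero section, where the mirror object is a flat bundle $(V,\nabla)$ on the punctured base. Such a bundle pulls back to holomorphic bundles on open parts of $X$ and $\check X$, and they asked for a condition on $V$ which makes these stable. They reduced the Hermitian-Yang-Mills equation to an equation on the base, whose solutions they named Poisson metrics. They then proved that a Poisson metric with the asymptotics of a parabolic structure $\Pi$ exists if and only if $(V,\nabla,\Pi)$ is polystable.

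The return from the base to the $K3$ surface was left open. The pulled-back connection has monodromy around the fibers over the punctures, and in general it has infinite energy, so it does not extend to $X$. One must therefore look for stable bundles on the compact surface which resemble it in the limit, and whose topology stays bounded. We show that they exist. Collapsing sequences, which include the families of Gross-Wilson, and convergence along them are defined in Section~\ref{sec:setting}.

\begin{cor}\label{cor:poisson}
Let $(V,\nabla,\Pi)$ be a polystable parabolic flat bundle of rank $r\geq2$ on $\mathbb{P}^1\setminus\{p_1,\dots,p_m\}$, with Poisson metric $H$. Let $f_k:X_k\to\mathbb{P}^1$ be a collapsing sequence of $K3$ surfaces. For all large $k$ there is a stable bundle $E_k\to X_k$ of rank $r$, with
\[
c_1(E_k)=0,\qquad c_2(E_k)\leq(3r+1)(m+1),
\]
such that the Hermitian-Yang-Mills connections of the $E_k$ converge to $V\otimes(\det V)^{-1/r}$ with the metric of determinant one induced by $H$.
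\end{cor}

The corollary holds for every complex structure in which the fibers are special Lagrangian. For a fibration with a section, rotating this complex structure through a right angle exchanges the two dual affine structures on the base. So the corollary applies to $\check X$ as well as to $X$.

Once the determinant is removed, a Poisson metric is a harmonic metric, that is, a solution of Hitchin's equations \cite{Hit}. It determines a Higgs field $\theta$. The metrics above are the \emph{tame} ones of Simpson \cite{Simp}, for which the eigenvalues of $\theta$ grow at most like a simple pole. There is a larger class of \emph{wild} harmonic bundles \cite{BB,Moc1}, for which the coefficients of $\det(\lambda-\theta)$ are only required to be meromorphic. We count the tame bundles among the wild ones. Our main theorem says that this is exactly the class which is seen by the $K3$ surface.

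\begin{thm}\label{thm:main}
Let $f_k:X_k\to\mathbb{P}^1$ be a collapsing sequence of $K3$ surfaces, let $P\subset\mathbb{P}^1$ be finite, and let $\cH$ be a unimodular harmonic bundle of rank $r\geq2$ on $\mathbb{P}^1\setminus P$. The following are equivalent.
\begin{itemize}
\item[(i)] There are $SU(r)$ instantons $A_k$ on $X_k$, for all large $k$, which have bounded charge and converge to $\cH$.
\item[(ii)] The coefficients of the characteristic polynomial of the Higgs field of $\cH$ are meromorphic on $\mathbb{P}^1$.
\end{itemize}
Moreover, if $\cH$ has a pole of order at most $q_p\geq1$ at each $p\in P$, then the $A_k$ can be chosen irreducible, with charge at most
\[
(3r+1)\Big(1+\sum_{p\in P}q_p\Big).
\]
\end{thm}

There is no condition on the residues, the parabolic weights or the Stokes data. The bundle $\cH$ may be reducible, and the punctures may lie under singular fibers of any type. The bound on the charge is what gives the theorem its content. For a fixed metric, a limit of instantons of bounded charge has removable singularities \cite{Uhl}, while approximation theorems of Runge type \cite{Don3} allow the charge to diverge.

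The same method applies to multisections other than the zero section. A holomorphic curve in an elliptic $K3$ surface with a section becomes, after rotation, a special Lagrangian in the mirror. The semi-flat transform appearing in the next statement is recalled in Section~\ref{sec:branes}.

\begin{thm}\label{thm:branes}
Let $f:X\to\mathbb{P}^1$ be an elliptic $K3$ surface with a section $\Sigma_0$ and $24$ nodal fibers, and let $g_\epsilon$ be the Ricci-flat metrics of Gross-Wilson. Let $\Gamma\subset X$ be a smooth connected curve, linearly equivalent to $n\Sigma_0$ plus a multiple of the fiber. Assume that $\Gamma$ is simply branched over $\mathbb{P}^1$ and transverse to the singular fibers. Let $\mathbb{V}$ be an irreducible complex local system of rank $r$ on $\Gamma$, with $nr\geq2$.

Then for all small $\epsilon$ there are irreducible $SU(nr)$ instantons on $(X,g_\epsilon)$, of fixed charge, whose difference from the semi-flat transform of $(\Gamma,\mathbb{V})$ tends to zero smoothly away from the singular fibers and the fibers over the branch points.
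\end{thm}

Earlier work on collapsing instantons is concerned mainly with abelian limits. Nishinou \cite{Nis} studied rank two bundles on collapsing four-tori. On $K3$ surfaces, Datar-Jacob \cite{DJ} proved convergence on the generic fiber for a fixed holomorphic bundle. Datar-Jacob-Zhang \cite{DJZ} proved a version of Fukaya's conjecture under a non-degeneracy assumption on the spectral covers of \cite{FMW}, and their limit is the transform of a flat $U(1)$ connection on a multisection. On a product of elliptic curves, Fu \cite{Fu} and Fu-Zhang \cite{FZ} described the instantons coming from a smooth double cover up to exponentially small errors. The case $r=1$ of Theorem~\ref{thm:branes} is close to these results.

In Theorem~\ref{thm:main}, and in Theorem~\ref{thm:branes} for $r>1$, the limiting spectral cover is non-reduced and the limit solves a non-abelian equation. The algebraic counterpart of Theorem~\ref{thm:branes} is the degeneration of sheaves on a $K3$ surface to Higgs bundles, due to Donagi-Ein-Lazarsfeld \cite{DEL}. Harmonic bundles with poles are also known to describe the ends of instantons on $T^2\times\mathbb{R}^2$, by work of Biquard-Jardim \cite{BJ} and Mochizuki \cite{Moc2}.

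The paper is arranged as follows. In Section~\ref{sec:setting} we observe that a harmonic bundle lifts to an exact instanton for the true Ricci-flat metric, even across the singular fibers. Thus the only difficulty lies over the punctures. Section~\ref{sec:dirichlet} collects facts about the Dirichlet problem.

Section~\ref{sec:split} contains the main step. We split an arbitrary meromorphic singularity into a bounded number of \emph{elementary} ones, whose monodromy is a transvection. A wild pole is first unfolded into tame poles. A tame pole is then replaced by a small cluster of elementary ones with irreducible monodromy. Irreducibility holds the harmonic metric in place at the scale of the cluster, and this reproduces the prescribed asymptotics in the limit. In Section~\ref{sec:thooft} we show that an elementary singularity is the limit of a single 't~Hooft instanton, built from a Green's function of the $K3$ surface. In Section~\ref{sec:existence} we correct the resulting approximate solution, with estimates that are uniform in the collapse. The implication (i)$\Rightarrow$(ii) is proved in Section~\ref{sec:converse}, and Theorem~\ref{thm:branes} in Section~\ref{sec:branes}.

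Several tools are borrowed. Exhausting by Dirichlet problems, and locating a supremum by subharmonicity, follow \cite{Don2,CJY}. Our use of irreducibility is a quantitative form of the mechanism behind Corlette's theorem \cite{Cor}. The perturbation scheme and its norm are those of Taubes \cite{Tau}. We do not claim that the bound on the charge is sharp, and we do not treat singular multisections or compactness for arbitrary sequences of instantons.

\section{Geometric setting and the lift of a harmonic bundle}\label{sec:setting}

Give $B=\mathbb{P}^1$ its round metric. On a hyperk\"ahler four-manifold we write $I_1,I_2,I_3$ or $I,J,K=IJ$ for the complex structures, and we let them act on one-forms through the metric. The K\"ahler forms $\omega_I,\omega_J,\omega_K$ trivialize $\Lambda^+$. An instanton is Hermitian-Yang-Mills for every complex structure in the hyperk\"ahler family. On a compact manifold, an $SU(r)$ instanton which is \emph{irreducible}, meaning that its adjoint bundle has no non-zero parallel section, defines a stable bundle for each of them \cite{Kob}. Our sign convention is $\Delta=-d^*d$.

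\begin{defn}
A \emph{collapsing sequence} consists of hyperk\"ahler $K3$ surfaces $(X_k,g_k)$, $I$-holomorphic elliptic fibrations $f_k:X_k\to B$, and a finite set $S\subset B$, such that:
\begin{itemize}
\item[(C1)] The diameter of $X_k$ and $\sup|df_k|$ are bounded independently of $k$.
\item[(C2)] Over each compact $Q\subset B\setminus S$, and for $k$ large, $|df_k|$ is bounded away from zero, and the curvature of $g_k$ and all covariant derivatives of the curvature and of $df_k$ are bounded, independently of $k$. The intrinsic diameters of the fibers over $Q$ tend to zero uniformly.
\end{itemize}
\end{defn}

For example, take any projective elliptic $K3$ surface $f:X\to B$, any K\"ahler class $\alpha$, and the Ricci-flat metrics in the classes $f^*c_1(\mathcal{O}(1))+t_k\alpha$ with $t_k\to0$. Then (C1) is proved in \cite{Tos1,Tos2} and (C2) in \cite[Section 4]{GTZ}. The fibers are special Lagrangian for $J$, and it is the surfaces $(X_k,J)$ which approach a large complex structure limit \cite[Section 1]{GW}.

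By (C2), over a compact set $Q\subset B\setminus S$ the exponential maps give immersed charts of uniform size and uniformly bounded geometry. All local elliptic estimates are applied in these charts, and all $C^\ell$ norms are taken with respect to $g_k$.

\begin{lem}\label{lem:descent}
Let $W$ be a vector bundle over an open subset of $B\setminus S$. Let $u_k$ be sections of $f_k^*W$, bounded in every $C^\ell$ over compact sets. Then there is a smooth section $u$ of $W$ such that, along a subsequence, $u_k-f_k^*u\to0$ in every $C^\ell$ over compact sets.
\end{lem}

\begin{proof}
By (C2), $f_k$ has local sections $s_k$ over discs of uniform size, with bounded derivatives. A subsequence of $u_k\circ s_k$ converges smoothly to some $u$. Since $u_k$ is uniformly Lipschitz and the fibers shrink, $u_k-f_k^*u\to0$ uniformly. Interpolation gives the higher derivatives.
\end{proof}

A \emph{pair} $\cH$ on a Riemann surface consists of a Hermitian bundle $(V,H)$, a unitary connection $D$, and a one-form $\Psi$ with values in self-adjoint endomorphisms. It is \emph{unimodular} if $D$ is an $SU(r)$ connection and $\Tr\Psi=0$. Set
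\[
\mu(\cH)=\big(F_D+\Psi\wedge\Psi,\ D\Psi,\ D{\star}\Psi\big).
\]
The pair is a \emph{harmonic bundle} if $\mu=0$. In that case $\nabla=D-\Psi$ is flat and $H$ is a harmonic metric for it. Also $\theta=\Psi^{1,0}$ is holomorphic, and $H$ is a harmonic metric for the Higgs bundle $(\dbar_D,\theta)$.

We say that $\cH$ has a \emph{pole of order at most $q\geq1$} at a puncture $z=0$ if the eigenvalues of $\theta/dz$ are $O(|z|^{-q})$. The coefficients of the characteristic polynomial are meromorphic exactly when this holds for some $q$. Simpson's main estimate \cite{Simp}, in the form \cite[Proposition 2.1]{Moc3}, says that for a harmonic bundle on the unit disc, $|\theta|(0)\leq C_r(1+\Lambda)$, where $\Lambda$ is the supremum of the moduli of the eigenvalues. After rescaling, we see that the pole has order at most $q$ if and only if $|\Psi|=O(|z|^{-q})$. The case $q=1$ is the tame case.

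Let $f$ be an $I$-holomorphic map from a hyperk\"ahler four-manifold to a Riemann surface. The \emph{lift} of a pair $\cH$ is the unitary connection
\[
\cA(\cH)=f^*D+iJf^*\Psi .
\]

\begin{lem}\label{lem:lift}
There is a universal constant $c>0$ such that $|F^+_{\cA(\cH)}|=c\,|df|^2\,f^*|\mu(\cH)|$. The $(0,1)$ part of $\cA(\cH)$ is $(f^*\nabla)^{0,1}$ for the complex structure $J$, and $f^*\dbar_D+iJf^*\theta$ for the complex structure $I$.
\end{lem}

\begin{proof}
We omit $f^*$. For one-forms $\alpha,\beta$ we have
\begin{equation}\label{eq:kahler}
\langle\alpha\wedge\beta,\omega_{I_a}\rangle=\langle I_a\alpha,\beta\rangle,\qquad \langle D\alpha,\omega_{I_a}\rangle=D^*(I_a\alpha).
\end{equation}
Take a holomorphic coordinate $z=x+iy$ on the base, and put $e=dx$ and $\nu=|e|^2$. Then $dy=Ie$, and $x,y$ are harmonic. Write $\Psi=\Psi_1dx+\Psi_2dy$ and $F_D=F_{12}\,dx\wedge dy$. The curvature of the lift is
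\[
F=F_{12}\,e\wedge Ie+[\Psi_1,\Psi_2]\,Je\wedge Ke+iD(J\Psi).
\]
Since $D\Psi$ is a multiple of $e\wedge Ie$, we have $D^*(K\Psi)=\langle D\Psi,\omega_K\rangle=0$. Now \eqref{eq:kahler} gives
\begin{align*}
\langle F,\omega_I\rangle&=\nu\,(F_{12}+[\Psi_1,\Psi_2]),\\
\langle F,\omega_J\rangle&=-iD^*\Psi=i\nu\,(D_1\Psi_1+D_2\Psi_2),\\
\langle F,\omega_K\rangle&=-iD^*(I\Psi)=-i\nu\,(D_1\Psi_2-D_2\Psi_1).
\end{align*}
This proves the first claim. The second holds because $J=i$ on forms of type $(0,1)$ for $J$, and because $J$ exchanges the types $(1,0)$ and $(0,1)$ for $I$.
\end{proof}

For a semi-flat metric, this is the connection considered in \cite[Section 2]{CJY}. We write $\cA_k(\cH)$ for the lift to $X_k$.

\begin{defn}
Let $\cH$ be a unimodular harmonic bundle on $B\setminus P$. Connections $A_k$ on $SU(r)$ bundles $E_k\to X_k$ \emph{converge to} $\cH$ if, for every compact $Q\subset B\setminus(P\cup S)$, there are isomorphisms $E_k\cong f_k^*V$ over $f_k^{-1}(Q)$, for $k$ large, under which $A_k-\cA_k(\cH)\to0$ in every $C^\ell$.
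\end{defn}

\begin{ex}\label{ex:thooft}
Let $e_1,e_2,e_3\in\mathfrak{su}(2)$ be the unit quaternions, with $e_1e_2=e_3$. Let $\phi$ be a positive harmonic function on an open subset of a hyperk\"ahler four-manifold, and put $\alpha=d\log\phi$. The 't~Hooft ansatz (see \cite{JNR,AHS}) is
\[
A(\phi)=d+\tfrac12\big(I\alpha\,e_1+J\alpha\,e_2+K\alpha\,e_3\big).
\]
The $e_1$ component of the curvature is $\frac12d(I\alpha)+\frac12J\alpha\wedge K\alpha$. By \eqref{eq:kahler} it is orthogonal to $\omega_J$ and $\omega_K$, and its product with $\omega_I$ is $\frac12(|\alpha|^2-d^*\alpha)=0$. The other components are similar, so $A(\phi)$ is an instanton.

If $\phi=-\log|z|$ is pulled back from the punctured unit disc, then $A(\phi)$ is the lift of the harmonic bundle
\[
D=d+\tfrac12{\star}\alpha\,e_1,\qquad \Psi=-\tfrac i2\big(\alpha\,e_2-{\star}\alpha\,e_3\big).
\]
On a circle about the origin, the flat connection is $d+(2\log|z|)^{-1}(e_1-ie_3)\,d\arg z$, and $e_1-ie_3$ is a non-zero nilpotent. Up to normalization this is the rank two model of \cite[Section 5]{CJY}. Let $\mathcal{M}$ be its direct sum with the trivial pair of rank $r-2$. The monodromy of $\mathcal{M}$ is a \emph{transvection}, that is, a unipotent matrix $T$ such that $T-1$ has rank one. All transvections are conjugate in $SL_r(\C)$.
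\end{ex}

\begin{defn}
A puncture of a unimodular harmonic bundle is \emph{elementary} if, in some coordinate centered there, the flat bundle is isomorphic to that of $\mathcal{M}$, by an isomorphism under which the two metrics are mutually bounded.
\end{defn}

\section{The Dirichlet problem}\label{sec:dirichlet}

We shall vary the metric in three settings: on a holomorphic bundle over a K\"ahler surface, on a flat bundle over a plane domain, and on a Higgs bundle over a plane domain. A \emph{solution} is a metric with $\Lambda F=0$ in the first case, and a harmonic metric in the other two. By Lemma~\ref{lem:lift}, applied to the product of the domain with a flat torus, the last two settings are translation invariant cases of the first.

For metrics $H$ and $H'=Hh$ put $\sigma(H,H')=\Tr h+\Tr h^{-1}-2r$. We use the following known facts.
\begin{itemize}
\item[(D1)] On a compact connected domain with smooth non-empty boundary, there is a unique solution with given boundary values \cite[Theorem 1]{Don2}. By uniqueness it inherits the symmetries of the data, and it has determinant one if the data do.
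\item[(D2)] If $H'$ is a solution, then $\Delta\sigma\geq-C|\Lambda F_H|(\sigma+2r)$ \cite{Don1,Don2}. If both metrics are solutions then $\sigma$ is subharmonic. In the flat setting it is then harmonic only if $\nabla h=0$.
\item[(D3)] If $H'$ is a solution and $h,h^{-1}$ are bounded, then all derivatives of $h$ are bounded in the interior, in terms of these bounds and the local geometry of the base and of $H$ \cite[Proposition 1]{BS}, \cite[Theorem C.1]{JW}.
\end{itemize}

A metric of determinant one on a flat bundle is an equivariant map $u$ into the non-positively curved symmetric space $Y=SL_r(\C)/SU(r)$, and $|du|$ is a constant multiple of $|\Psi|$. Suppose that $u'$ is harmonic, and let $\tau(u)$ be the tension field of $u$. The second variation formula for the distance \cite{SY1} shows that $\varrho=\operatorname{dist}_Y(u,u')$ satisfies
\begin{equation}\label{eq:distance}
\tfrac12\Delta\varrho^2\geq\big(|du'|-|du|\big)^2-\varrho\,|\tau(u)| .
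\end{equation}
Moreover, in a flat coordinate $|du'|^2$ is subharmonic, by the Bochner formula.

\begin{lem}\label{lem:order}
Suppose two harmonic metrics of determinant one on a flat bundle over a punctured disc are mutually bounded. If one has a pole of order at most $q$, then so does the other.
\end{lem}

\begin{proof}
Integrate \eqref{eq:distance} against a cut-off function on the disc of radius $|z_0|/2$ about $z_0$, and apply the mean value inequality to $|du'|^2$. This gives $|du'|(z_0)\leq C(|z_0|^{-1}+\sup|du|)$, where the supremum is over that disc.
\end{proof}

The next lemma lets us pass from a model solution to any solution which is mutually bounded with it. Let $U=\{|z|\leq R\}$ be a coordinate disc centered at $p$, and let $U^*=U\setminus\{p\}$.

\begin{lem}\label{lem:correct}
Let $\cH_0$ be a unimodular harmonic bundle on a neighborhood of $U^*$, with metric $H_0$ and Higgs field $\theta$. Let $H_0h$ be a second metric, with $\det h=1$ and $h$ bounded.
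\begin{itemize}
\item[(a)] Suppose $H_0h$ is harmonic for the Higgs bundle of $\cH_0$. Let $P_n\ni p$ be finite sets tending to $p$. Let $\theta_n$ be trace-free Higgs fields on $U\setminus P_n$ for which $H_0$ is harmonic, and which converge smoothly to $\theta$ on compact subsets of $U^*$. Then there are harmonic metrics $H_0h_n$ for $\theta_n$ with $\det h_n=1$ and $h_n\to h$.
\item[(b)] Suppose $H_0h$ is harmonic for the flat bundle of $\cH_0$, and $U^*\cap S=\emptyset$. Let $A_k$ be $SU(r)$ instantons on $f_k^{-1}(U)$ which converge to $\cH_0$ over compact subsets of $U^*$. Then their $J$-holomorphic structures have solutions, given by endomorphisms $h_k$, with $\det h_k=1$ and $h_k-f_k^*h\to0$.
\end{itemize}
In both cases the convergence is smooth over compact subsets of the interior of $U^*$.
\end{lem}

\begin{proof}
For (b), solve the Dirichlet problem on $f_k^{-1}(U)$ with boundary value $f_k^*h$. By (D2) and the maximum principle, $h_k$ and $h_k^{-1}$ are uniformly bounded.

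Over the collar $R/2\leq|z|\leq R$, the metric defined by $f_k^*h$ has uniformly bounded curvature. So the function $\sigma_k$ which compares it with the solution is uniformly bounded, satisfies $\Delta\sigma_k\geq-C$, and vanishes over $|z|=R$. Since $\Delta f_k^*|z|^2=4\nu\geq c$ there, the maximum principle gives
\[
\sigma_k\leq C(R^2-|z|^2).
\]
By (D3) and Lemma~\ref{lem:descent}, every subsequence of $h_k$ has a further subsequence converging to some $h'$. By Lemma~\ref{lem:lift}, $H_0h'$ is harmonic. Now $\sigma(H_0h,H_0h')$ is bounded and subharmonic on $U^*$, and tends to zero at $\del U$. It therefore vanishes, and $h'=h$.

For (a), remove small discs about the points of $P_n$, and solve with boundary value $h$ on $\del U$ and $1$ on the new circles. The two estimates above hold uniformly. Shrink the discs, using (D3), to obtain $h_n$, and conclude as before.
\end{proof}

\section{Splitting a puncture into elementary punctures}\label{sec:split}

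This section takes place entirely on the base, and all pairs are unimodular unless we say otherwise. Convergence of pairs means smooth convergence on compact sets, after unitary identifications. The main result of the section is

\begin{thm}\label{thm:split}
Let $\cH$ be a harmonic bundle on a punctured neighborhood of $p$, with a pole of order at most $q$. Let $\delta>0$, and let $U$ be a small disc about $p$. Then there is a set $P'\subset U$ of at most $(3r+1)q$ points, and a pair $\cH'$ on $U\setminus P'$, such that:
\begin{itemize}
\item $\cH'=\cH$ near $\del U$;
\item $\cH'$ is harmonic near $P'$, and each point of $P'$ is elementary;
\item $|\mu(\cH')|\leq\delta$ everywhere.
\end{itemize}
\end{thm}

We begin with tame poles. The global case of the following proposition will be used later to remove reducibility.

\begin{prop}\label{prop:tame}
Let $M$ be either $B$ or a closed disc. Let $P$ be a finite subset of its interior, and let $\cH$ be a harmonic bundle on $M\setminus P$ which is tame at $p\in P$. Then there are sets $P_n$ of at most $3r+1$ points, tending to $p$, and harmonic bundles $\cH_n$ on the complement of $(P\setminus\{p\})\cup P_n$, such that:
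\begin{itemize}
\item $\cH_n$ has irreducible monodromy, and each point of $P_n$ is elementary;
\item $\cH_n\to\cH$ on the interior of $M\setminus P$;
\item any bound on the order of the pole of $\cH$ at a point of $P\setminus\{p\}$ also holds for $\cH_n$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the new monodromy.} Let $z$ be a coordinate at $p$ and put $w=z/\rho$. By tameness, the harmonic map of $\cH$ has gradient bounded independently of $\rho$ on $\frac12\leq|w|\leq8$, in the metric $|dw|^2$. Use a flat frame which is orthonormal and unimodular at $w=2$. Along some sequence $\rho_n\to0$ these maps converge smoothly on the universal cover of $1\leq|w|\leq4$, and the monodromies $g_n$ converge to some $g\in SL_r(\C)$.

Every element of $SL_r(\C)$ is a product of at most $r+1$ transvections \cite{Die}. The $r$ transvections $1+E_{j,j+1}$, $j\in\mathbb{Z}/r$, where $E_{ij}$ are the matrix units, generate an irreducible group. Inserting each of them next to its inverse, we can write
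\[
g=T_1\cdots T_N,\qquad N\leq3r+1,
\]
where the $T_j$ are transvections which generate an irreducible group.

Consider the map $(c_1,\dots,c_N)\mapsto\prod_jc_jT_jc_j^{-1}$. After right translation, its differential at the identity is
\[
(\xi_j)\mapsto\sum_j\Ad(T_1\cdots T_{j-1})(1-\Ad T_j)\xi_j .
\]
An element of $\mathfrak{sl}_r$ which is Killing-orthogonal to the image commutes with $T_1$, then with $T_2$, and so on. It is therefore zero, and the map is a submersion. Hence $g_n=T_{1,n}\cdots T_{N,n}$, where $T_{j,n}=c_{j,n}T_jc_{j,n}^{-1}$ and $c_{j,n}\to1$. For large $n$ the $T_{j,n}$ also generate an irreducible group.

Fix distinct points $\zeta_1,\dots,\zeta_N$ in $|w|<1$, and let $P_n=\{\rho_n\zeta_j\}$. Extend the flat bundle of $\cH$ from $|w|\geq1$ across the unit disc punctured at the $\zeta_j$, with local monodromies $T_{j,n}$. Call the result $V_n$.

\emph{Step 2: a reference metric.} Put $W=\{|w|<4\}\setminus\{\zeta_j\}$. Using a fixed partition of unity, and normalizing the determinant, choose metrics $H_n^0$ on $V_n$ with the following properties. They equal $H$ outside $|w|<3$. They equal the metric of $\mathcal{M}$ on fixed small $w$-discs about the $\zeta_j$. Finally, the corresponding maps $u_n$ converge smoothly on the universal cover of $W$.

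Fix compact connected smooth domains $W_0\Subset W_1\Subset W_2\subset W$ such that $H_n^0$ is harmonic outside $W_0$, and $W_0$ carries the fundamental group of $W$. On $W_2$, both $|du_n|$ and $|\tau(u_n)|$ are uniformly bounded in the metric $|dw|^2$.

\emph{Step 3: the uniform estimate.} Remove from $M$ very small discs about the points of $(P\setminus\{p\})\cup P_n$. Solve the Dirichlet problem for $V_n$ with boundary value $H_n^0$, and let $u'$ be the resulting harmonic map. Put $\varrho=\operatorname{dist}_Y(u_n,u')$ and $m=\max\varrho$. We claim that
\begin{equation}\label{eq:pin}
m\leq C,
\end{equation}
for all large $n$, where $C$ depends neither on $n$ nor on the removed discs.

By \eqref{eq:distance}, $\varrho^2$ is subharmonic outside $W_0$, and it vanishes on the boundary. So its maximum is attained at some $w_0\in W_0$. Let $G_0$ be the Dirichlet Green's function of $W_2$ with pole $w_0$. Since $\varrho^2(w_0)$ is at least the maximum of $\varrho^2$ on $\del W_2$, Green's formula gives $\int_{W_2}G_0\,\Delta\varrho^2\leq0$. By \eqref{eq:distance},
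\[
\int_{W_2}G_0\,\big(|du'|-|du_n|\big)^2\leq Cm .
\]
We have $G_0\geq c$ on $W_1$, so $\int_{W_1}|du'|^2\leq C(1+m)$. As $|du'|^2$ is subharmonic,
\[
\sup_{W_0}|du'|\leq C\sqrt{1+m}.
\]
Fix $o\in Y$, and let $y$ be the value of $u'$ at a fixed lift of a base point of $W_0$. Define the displacement function $\beta_n(x)=\sum_j\operatorname{dist}_Y(x,T_{j,n}x)$. The gradient bound gives
\begin{equation}\label{eq:displace}
\beta_n(y)\leq C\sqrt{1+m},\qquad \operatorname{dist}_Y(o,y)\geq m-C\sqrt{1+m}.
\end{equation}

The functions $\beta_n$ are convex, and they converge locally uniformly to the displacement function $\beta$ of the $T_j$. This function is proper. Otherwise, by convexity, it would be bounded on a geodesic ray. The endpoint of the ray would then be fixed by all the $T_j$, so they would preserve a non-trivial flag, which contradicts irreducibility.

Choose $R_0$ such that $\beta\geq\beta(o)+2$ on the sphere of radius $R_0$ about $o$. For large $n$ we have $\beta_n\geq\beta_n(o)+1$ on that sphere. By convexity, $\beta_n(x)\geq\operatorname{dist}_Y(o,x)/R_0$ outside it. Comparing this with \eqref{eq:displace} gives $m\leq C\sqrt{1+m}$, which proves \eqref{eq:pin}.

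\emph{Step 4: the limit.} Shrink the removed discs. By (D3) we obtain a harmonic metric $H_n$ on $V_n$ at distance at most $C$ from $H_n^0$. This defines $\cH_n$. The points of $P_n$ are elementary, and Lemma~\ref{lem:order} applies at the other punctures.

Along a subsequence, $H_n$ converges on the interior of $M\setminus P$ to a harmonic metric $Hh$ with $h$ bounded. The function $\sigma(H,Hh)$ is bounded and subharmonic, so it extends subharmonically across $P$.

If $M$ is a disc, then near $\del M$ the functions $\varrho^2$ of Step 3 are subharmonic and uniformly bounded, and they vanish on $\del M$. So they are bounded by a fixed multiple of the distance to $\del M$. Thus $\sigma$ tends to zero at $\del M$, and $h=1$.

If $M=B$, then $\sigma$ is constant, and $\nabla h=0$ by (D2). In this case $h^{1/2}$ is a flat isometry from $Hh$ to $H$. In both cases the limit is isomorphic to $\cH$.
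\end{proof}

To treat a pole of higher order we separate its irregular part. The next lemma is a weak form of the asymptotic orthogonality proved in \cite{Moc1}, and we include a short proof.

\begin{lem}\label{lem:irregular}
Let $(V,\theta,H)$ be a harmonic bundle on a punctured disc, with a pole of order at most $q$. On a smaller punctured disc there are a harmonic metric $H_0$ for $(V,\theta)$, mutually bounded with $H$ and of the same determinant, and a trace-free holomorphic $\operatorname{End}(V)$-valued one-form $\Xi$, with the following properties. Locally, $V$ is an $H_0$-orthogonal sum of $\theta$-invariant holomorphic subbundles on which $\Xi$ is scalar. Moreover $|\Xi|=O(|z|^{-q})$, and the eigenvalues of $\theta-\Xi$ are $O(|z|^{-1})$.
\end{lem}

\begin{proof}
In this proof the summands need not be unimodular. Pass to a cover $z=\zeta^m$ on which the eigenvalues of $\theta$ are meromorphic one-forms. Write each of them as $d\fa+O(d\zeta/\zeta)$, with $\fa\in\zeta^{-1}\C[\zeta^{-1}]$. Grouping the generalized eigenspaces according to $\fa$ gives a holomorphic splitting $V=\bigoplus V_\fa$ near the puncture.

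We first make an observation. Suppose a $\theta$-invariant holomorphic splitting $V=\bigoplus V_i$ has bounded projections. Then $H^\oplus=\bigoplus H|_{V_i}$ is mutually bounded with $H$. Solve the Dirichlet problem with boundary value $H^\oplus$ on annuli which exhaust the punctured disc. The solutions are direct sums by (D1), and they are uniformly mutually bounded with $H$ by (D2). A limit of them is a harmonic metric, mutually bounded with $H$, for which the splitting is orthogonal.

We claim that the projections onto the $V_\fa$ are bounded, and we argue by induction on the rank. There is nothing to prove if only one $\fa$ occurs. Subtracting a scalar holomorphic form from $\theta$ does not affect harmonicity, so we may assume that $\fa=0$ occurs. Let $s\geq1$ be the largest order of a pole among the $\fa$. By the main estimate, the endomorphism $\zeta^{s+1}\theta/d\zeta$ is bounded. Its eigenvalues tend to at least two distinct limits. By the resolvent formula, the spectral projections onto the corresponding clusters are bounded. The observation makes the clusters orthogonal, and the inductive hypothesis applies to each of them. This proves the claim.

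Now apply the observation to $\bigoplus V_\fa$, after multiplying $H^\oplus$ by a function so that its determinant is that of $H$. The data are invariant under the deck group, so the resulting metric $H_0$ descends. So does $\Xi=\bigoplus d\fa\cdot1_{V_\fa}$. Finally, $\Tr\Xi$ is the part of $\Tr\theta=0$ with poles of order at least two, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Suppose harmonic bundles $\cH_n$ converge to $\cH$ on an annulus. Interpolating with a fixed cut-off function gives pairs which equal $\cH_n$ inside the annulus and $\cH$ outside it, and for which $\sup|\mu|\to0$. For $q=1$, the theorem follows from this remark and Proposition~\ref{prop:tame}.

For $q\geq2$, take $H_0$ and $\Xi$ from Lemma~\ref{lem:irregular}, and unfold the pole by setting
\[
\theta_\rho=\theta-\Xi+\frac{z^{q-1}}{z^{q-1}-\rho^{q-1}}\,\Xi .
\]
The difference $\theta_\rho-\theta$ is scalar on each of the orthogonal summands, so $H_0$ is harmonic for $\theta_\rho$. The singularities of $\theta_\rho$ are at $0$ and at the $q-1$ roots of $z^{q-1}=\rho^{q-1}$. All of them are tame, and this property depends only on the Higgs field.

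By Lemma~\ref{lem:correct}(a) there are harmonic metrics for $\theta_\rho$ which converge to $H$ as $\rho\to0$. Interpolating for small $\rho$ gives a pair with $|\mu|\leq\delta$ which is harmonic near its $q$ tame punctures. Now apply the case $q=1$ on disjoint small discs about these punctures.
\end{proof}

\section{A local instanton near an elementary puncture}\label{sec:thooft}

We now return to the $K3$ surfaces, and show that an elementary puncture costs one unit of charge. The point $p$ below is allowed to lie in $S$.

\begin{prop}\label{prop:fill}
Let $p$ be an elementary puncture of $\cH$, and let $U$ be a sufficiently small disc about $p$. For large $k$ there are smooth $SU(r)$ connections $A_k$ over $f_k^{-1}(U)$, equal to $\cA_k(\cH)$ near the boundary, such that $\sup|F_{A_k}^+|\to0$. The underlying bundle is obtained from a bundle pulled back from $U$ by a clutching map of degree $\pm1$ at one point.
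\end{prop}

\begin{proof}
Use the coordinate $z$ in which $\cH$ is compared with $\mathcal{M}$. Take a slightly larger disc $U'=\{|z|\leq R'\}$, with $R'<1$, such that $U'\setminus\{p\}$ avoids $S$. Choose any point $x_k\in f_k^{-1}(p)$, and let $a_k$ be the area of a fiber. Let $G_k$ solve
\[
-\Delta G_k=2\pi a_k\,\delta_{x_k}\quad\text{on }f_k^{-1}(U'),\qquad G_k=0\quad\text{on the boundary}.
\]
For a function $\psi$ on $U'$ we have
\[
(\Delta f_k^*\psi)\,d\mathrm{vol}=f_k^*(\Delta\psi\,dx\wedge dy)\wedge\omega_I .
\]
Testing the equation for $G_k$ against $f_k^*\psi$, with $\psi=0$ on $\del U'$, shows that the average of $G_k$ over the fiber at $z$, with respect to $\omega_I$, is exactly $\log(R'/|z|)$.

Thus $\phi_k=G_k-\log R'$ is positive and harmonic away from $x_k$, with fiber averages $-\log|z|$. Over compact subsets of the interior of $U'\setminus\{p\}$, the gradient estimate for positive harmonic functions \cite{SY2} bounds $|d\log\phi_k|$. Since the fibers shrink, $\phi_k+f_k^*\log|z|\to0$ uniformly there, and hence in every $C^\ell$. So the instantons $A(\phi_k)$ of Example~\ref{ex:thooft}, extended trivially to rank $r$, converge to $\mathcal{M}$ over compact subsets of $U\setminus\{p\}$.

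Fix $k$, and let $s$ be the distance to $x_k$. In normal coordinates $\phi_k=cs^{-2}(1+O(s))$, with the corresponding estimates for derivatives. Hence
\[
A(\phi_k)=d-\sum_a\frac{I_a^0\,ds}{s}\,e_a+b,\qquad |b|+s|\nabla b|=O(1),
\]
where the $I_a^0$ are the constant complex structures of the tangent space. The leading term is the Maurer-Cartan form of a map $S^3\to SU(2)$ of degree $\pm1$, and so is flat. Therefore the curvature is $O(s^{-1})$, which is square integrable. By Uhlenbeck's theorem \cite{Uhl}, $A(\phi_k)$ extends to a smooth instanton across $x_k$. The degree of the clutching map is the limit of the Chern-Simons integrals over small spheres, which is $\pm1$.

The metric of $\cH$ is a harmonic metric on the flat bundle of $\mathcal{M}$, mutually bounded with the model. By Lemma~\ref{lem:correct}(b), we can change the metric on the $J$-holomorphic bundle of $A(\phi_k)$ to obtain instantons which converge to $\cH$ over the interior of $U\setminus\{p\}$. Interpolating with $\cA_k(\cH)$ over a fixed annulus gives $A_k$.
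\end{proof}

\section{Solving the equation and the existence part of Theorem~\ref{thm:main}}\label{sec:existence}

Let $X$ be a compact hyperk\"ahler four-manifold of diameter at most $d_0$. Write $\langle v\rangle$ for the mean of a function over $X$, and let $G=(1-\Delta)^{-1}$. This operator has a positive symmetric kernel, and $G1=1$. Following Taubes \cite{Tau}, define
\[
\|v\|_*=\sup_XG|v| .
\]
Then $\langle|v|\rangle\leq\|v\|_*\leq\sup|v|$. For an $SU(r)$ connection $A$, let $\lambda_1(A)$ be the first eigenvalue of $\nabla_A^*\nabla_A$ on the adjoint bundle.

\begin{prop}\label{prop:perturb}
Given $d_0$, $r$ and $\lambda>0$, there are constants $\delta_0,C>0$ with the following property. If $\lambda_1(A)\geq\lambda$ and $\|F_A^+\|_*\leq\delta_0$, then there is a smooth adjoint-valued self-dual two-form $u$ such that $A+d_A^*u$ is an instanton and
\[
\sup|u|\leq C\|F_A^+\|_* .
\]
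\end{prop}

The constants do not involve the volume, the injectivity radius or the curvature of $X$, nor the full curvature of $A$.

\begin{proof}
Since $X$ is Ricci-flat, the Li-Yau estimate and volume comparison \cite{SY2} bound the heat kernel at times $t\geq\frac12$ by $C(d_0)/\mathrm{Vol}(X)$. Writing $G=\int_0^\infty e^{-t}e^{t\Delta}dt$, we obtain, for $w\geq0$,
\begin{equation}\label{eq:green}
Gw\leq\tfrac12\sup w+C\langle w\rangle .
\end{equation}

As $\Lambda^+$ is trivial and flat, $\nabla_A^*\nabla_A\geq\lambda$ on adjoint-valued self-dual forms. Suppose $\nabla_A^*\nabla_Au=v$. We claim that
\begin{equation}\label{eq:linear}
\sup|u|^2+\big\||\nabla_Au|^2\big\|_*\leq C\|v\|_*^2 .
\end{equation}
Kato's inequality gives $(1-\Delta)|u|\leq|v|+|u|$. Also $\lambda\langle|u|^2\rangle\leq\|v\|_*\sup|u|$. So by \eqref{eq:green},
\[
\sup|u|\leq\|v\|_*+\tfrac12\sup|u|+C\big(\lambda^{-1}\|v\|_*\sup|u|\big)^{1/2},
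\]
which bounds $\sup|u|$. To bound the gradient term, apply $G$ to
\[
|\nabla_Au|^2\leq|v||u|+\tfrac12|u|^2-\tfrac12(1-\Delta)|u|^2 .
\]
This proves \eqref{eq:linear}.

The scalar curvature and the self-dual Weyl curvature of $X$ vanish. So the Weitzenb\"ock formula reads $d_A^+d_A^*u=\frac12\nabla_A^*\nabla_Au+F_A^+\cdot u$, where the dot is a universal bilinear map. The equation to be solved is therefore
\begin{equation}\label{eq:asd}
\nabla_A^*\nabla_Au=-2F_A^+-2F_A^+\cdot u-2(d_A^*u\wedge d_A^*u)^+ .
\end{equation}
Regard the right hand side as a function $T(v)$ of $v=\nabla_A^*\nabla_Au$. By \eqref{eq:linear} and the Cauchy-Schwarz inequality for the kernel of $G$,
\[
\|T(v)-T(v')\|_*\leq C\big(\|F_A^+\|_*+\|v\|_*+\|v'\|_*\big)\|v-v'\|_* .
\]
For small $\delta_0$, $T$ is a contraction of the ball of radius $4\|F_A^+\|_*$. The iterates of $v=0$ are smooth, and by \eqref{eq:linear} the corresponding forms $u$ converge in $C^0\cap W^{1,2}$. The limit is a continuous weak solution of \eqref{eq:asd}. This system has diagonal principal part and quadratic growth in the gradient, so such a solution is smooth \cite[Chapter 8]{LU}.
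\end{proof}

The bound on $\lambda_1$ comes from a fixed part of the base.

\begin{lem}\label{lem:gap}
Let $Q\subset B\setminus S$ be a compact connected smooth domain, and let $\cH$ be a harmonic bundle whose monodromy on $Q$ is irreducible. If $A_k$ are $SU(r)$ connections on $X_k$ which converge to $\cH$ over $Q$, then $\liminf\lambda_1(A_k)>0$.
\end{lem}

\begin{proof}
Otherwise, along a subsequence, there are eigensections $u_k$ with $\langle|u_k|^2\rangle=1$ and eigenvalues tending to zero. By Kato's inequality and \eqref{eq:green}, they are uniformly bounded. The first non-zero eigenvalue of the scalar Laplacian is bounded below in terms of the diameter \cite{SY2}. Using Kato's inequality again, we get
\[
\langle|\nabla_{A_k}u_k|^2\rangle\to0,\qquad\big\langle(|u_k|-1)^2\big\rangle\to0 .
\]
Over the interior of $Q$, elliptic estimates bound $u_k$ locally in every $C^\ell$. By volume comparison, a ball of fixed radius contains a definite fraction of the volume of $X_k$. It follows that $\nabla_{A_k}u_k\to0$ and $|u_k|\to1$ locally uniformly over the interior of $Q$.

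By Lemma~\ref{lem:descent}, a subsequence of $u_k$ converges to a trace-free endomorphism $\xi$ on the base, with $|\xi|=1$ and
\[
f_k^*D\xi+iJf_k^*[\Psi,\xi]\to0 .
\]
The first term is horizontal and the second is vertical. Hence $D\xi=0$ and $[\Psi,\xi]=0$. So $\xi$ is flat, and Schur's lemma gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, (ii)$\Rightarrow$(i), and of the final assertion]
Put $N=(3r+1)(1+\sum q_p)$. By a diagonal argument, it suffices to prove the following. Given a compact set $Q\subset B\setminus(P\cup S)$, an integer $\ell$ and $\eta>0$, for all large $k$ there is an irreducible instanton of charge at most $N$ which is $\eta$-close to $\cA_k(\cH)$ in $C^\ell$ over $Q$.

Choose a point $p_0\notin Q\cup P$, regard it as a tame puncture, and apply Proposition~\ref{prop:tame} with $M=B$. The resulting $\cH_n$ converge to $\cH$ near $Q$, so $\cA_k(\cH_n)$ is close to $\cA_k(\cH)$ over $Q$, uniformly in $k$. We may therefore assume that $\cH$ has irreducible monodromy, at the price of $3r+1$ additional elementary punctures.

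Enlarge $Q$ to a connected smooth domain, avoiding $S$ and the punctures, on which the monodromy is irreducible. By Lemma~\ref{lem:gap} there is $\lambda>0$ such that, for large $k$, every connection on $X_k$ which equals $\cA_k(\cH)$ over $Q$ has $\lambda_1\geq\lambda$.

Let $\delta>0$. Apply Theorem~\ref{thm:split} on small discs about the points of $P$, disjoint from a fixed neighborhood of $Q$. We obtain a pair on $B$ with $|\mu|\leq\delta$ and at most $N$ punctures, all of them elementary. Lift this pair to $X_k$, and fill in each puncture by Proposition~\ref{prop:fill}. This gives a smooth connection $A_k'$ on a bundle $E_k\to X_k$, equal to $\cA_k(\cH)$ over the neighborhood of $Q$. By Lemma~\ref{lem:lift} and (C1),
\[
\sup|F^+_{A_k'}|\leq C\delta
\]
for large $k$, with $C$ independent of $\delta$. Every $SU(r)$ bundle on $B$ is trivial. So $E_k$ is obtained from the trivial bundle by at most $N$ clutchings of degree $\pm1$, and $c_2(E_k)\leq N$.

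For small $\delta$, Proposition~\ref{prop:perturb} gives an instanton $A_k=A_k'+d_{A_k'}^*u$ with $\sup|u|\leq C\delta$. Over the neighborhood of $Q$, the connection $A_k'$ is an instanton with bounded geometry. So Lemma~\ref{lem:interior} of the Appendix, applied to \eqref{eq:asd}, gives $\|u\|_{C^{\ell+1}}\leq C_\ell\delta$ over $Q$ once $\delta$ is small.

Now let $\delta$ tend to zero sufficiently slowly as $k\to\infty$. Then $A_k$ converges to $\cH$ over $Q$. By Lemma~\ref{lem:gap}, $\lambda_1(A_k)>0$ for large $k$, so $A_k$ is irreducible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poisson}]
The first homology of a punctured sphere is free, so the flat line bundle $\det V$ has an $r$-th root. The Poisson equation says that $\star\nabla{\star}\Psi$ is scalar. Hence $H$ induces a harmonic metric of determinant one on $V\otimes(\det V)^{-1/r}$.

Near each puncture this metric is mutually bounded with the normalization of the explicit model of \cite[Section 5]{CJY}, by the construction in \cite[Section 8]{CJY}. For that model $|\Psi|=O(|z|^{-1})$. So the metric is tame by Lemma~\ref{lem:order}, and Theorem~\ref{thm:main} applies with $q_p=1$.
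\end{proof}

\section{Limits of bounded charge are meromorphic}\label{sec:converse}

We now complete the proof of Theorem~\ref{thm:main}. The charge controls the number of zeros of $\det\theta$. To control the whole spectral curve, we tensor with instantons supplied by the existence theorem.

\begin{lem}\label{lem:zeros}
Suppose $SU(r)$ instantons $A_k$ of charge at most $N$ converge to a harmonic bundle $\cH$ on $B\setminus P$. If $\det\theta$ is not identically zero, then it vanishes at no more than $N-2r$ points of $B\setminus(P\cup S)$.
\end{lem}

\begin{proof}
Regard $E_k$ as a holomorphic bundle for $I$. Work over a coordinate disc in $B\setminus(P\cup S)$, trivialize $V$ there, and write $\theta=\Theta\,dz$. In the notation of Lemma~\ref{lem:lift}, the holomorphic symplectic form is
\[
\omega_J+i\omega_K=dz\wedge\nu^{-1}(Je+iKe).
\]
So $\nu^{-1}(Je+iKe)$ restricts to a holomorphic one-form $dw$ on each fiber, and $Jdz=\nu\,d\bar w$ there. The flat metric $|dw|^2$ is $\nu^{-1}$ times the induced metric, so its diameter tends to zero. By Lemma~\ref{lem:lift}, the $\dbar$-operator of $E_k$ on the fiber at $z$ is
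\[
\del_{\bar w}+a,\qquad a=i\nu\,\Theta(z)+o(1),
\]
where the error is uniformly small.

Let $\pi_0$ be the $L^2$ projection onto the constants, and let $\pi_1=1-\pi_0$. On functions of mean zero, the inverse of $\del_{\bar w}$ has norm bounded by a multiple of the diameter. Hence $T=\pi_1(\del_{\bar w}+a)\pi_1$ is invertible, and $\|T^{-1}\|\to0$. The space of holomorphic sections of $E_k$ on the fiber is therefore isomorphic to the kernel of the $r\times r$ matrix
\[
m_k(z)=\pi_0a\pi_0-\pi_0a\pi_1T^{-1}\pi_1a\pi_0=i\bar\nu_k(z)\,\Theta(z)+o(1).
\]
Here $\bar\nu_k\geq c>0$ is the mean of $\nu$, and $m_k$ is continuous in $z$.

Where $\det\Theta\neq0$, the fiber has no sections for large $k$. So the torsion-free sheaf $f_{k*}E_k$ is zero, and $R^1f_{k*}E_k$ is a torsion sheaf. By the Leray spectral sequence and Riemann-Roch, its length is
\[
-\chi(X_k,E_k)=c_2(E_k)-2r\leq N-2r .
\]
On a small circle about a zero of $\det\Theta$, the function $\det m_k$ has non-zero winding number for large $k$. So it vanishes at a point inside the circle. On the fiber over that point $H^0\neq0$, and hence $H^1\neq0$, as the degree is zero. By base change, the point lies in the support of $R^1f_{k*}E_k$. Applying this to any finite set of zeros proves the lemma.
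\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, (i)$\Rightarrow$(ii)]
Let the charges be at most $N$. Fix $p\in P$, and let $z$ be an affine coordinate on $\mathbb{P}^1$ centered at $p$. For $t\in\C$, consider the trivial rank two bundle with Higgs field $\mathrm{diag}(t,-t)\,dz/z$. This is a harmonic bundle with two tame punctures. By Section~\ref{sec:existence}, it is a limit of instantons of charge at most $21$. Their tensor products with the $A_k$ have charge at most $2N+21r$, and they converge to the tensor product of the two harmonic bundles.

Put $\chi(z,t)=\det(t-z\theta/dz)$. The determinant of the Higgs field of the tensor product is a non-vanishing multiple of $\chi(z,t)\chi(z,-t)$. For all but finitely many $t$ this is not identically zero. Fix a punctured disc $U^*$ about $p$ which avoids $P\cup S$. By Lemma~\ref{lem:zeros}, for each such $t$ the function $\chi(\cdot,t)$ vanishes at no more than $2N+21r$ points of $U^*$.

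Choose such a value $t_0$ for which the number of these points is largest, and surround the points by disjoint small discs. By Rouch\'e's theorem, for $t$ near $t_0$ each of the discs contains a zero of $\chi(\cdot,t)$. By maximality there are no other zeros. Hence, on a smaller punctured disc, the roots $t_1(z),\dots,t_r(z)$ of $\chi(z,\cdot)$ stay a definite distance from $t_0$.

The elementary symmetric functions of the $(t_j-t_0)^{-1}$ are therefore bounded, and so they extend holomorphically across $p$. The last of them is not identically zero. Dividing by it, we find that the symmetric functions of the $t_j-t_0$ are meromorphic at $p$. So are the coefficients of $\chi$.
\end{proof}

\section{Local systems on a multisection and the proof of Theorem~\ref{thm:branes}}\label{sec:branes}

Let $X$ be as in Theorem~\ref{thm:branes}, let $S$ be the set of singular values of $f$, and fix a holomorphic symplectic form $\Omega$. For a local holomorphic one-form $\beta$ on $B$, let $v_\beta$ be the real vertical vector field with $\iota_{v_\beta}\Omega=f^*\beta$. Flowing from $\Sigma_0$ for unit time defines a map $\exp:T^*B\to X$. It is a local biholomorphism onto the complement of the nodes, and a homomorphism on each fiber. Over $B\setminus S$ its kernel is a bundle of lattices, the periods. A local oriented basis $\lambda_1,\lambda_2$ of periods gives fiber coordinates $y_1,y_2\in\mathbb{R}/\mathbb{Z}$.

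We use the Ricci-flat metrics of \cite[Theorems 4.4 and 5.6]{GW} which are asymptotic to the standard semi-flat metric. We scale them so that the fibers have area $\epsilon^2$ and $\omega_J+i\omega_K=\epsilon\Omega$. They form a collapsing sequence along any $\epsilon_k\to0$. Over compact subsets of $B\setminus S$, and in every $C^\ell$,
\begin{equation}\label{eq:gw}
\omega_I=\epsilon^2dy_1\wedge dy_2+f^*\omega_B+O(e^{-c/\epsilon}),
\end{equation}
where $\omega_B$ is a fixed metric on $B\setminus S$. Call a tensor \emph{negligible} if it is $O(\epsilon^m)$ in $C^\ell$ for all $\ell$ and $m$.

Let $s=\exp\beta$ be a local holomorphic section over $B\setminus S$, with $\beta=b_1\lambda_1+b_2\lambda_2$ and $b_1,b_2$ real. The Poincar\'e connection is
\[
\mathcal{P}_s=d+2\pi i\,(b_1dy_2-b_2dy_1).
\]
Changing $\beta$ by a period changes $\mathcal{P}_s$ by a gauge transformation which equals $1$ on $\Sigma_0$, so these connections patch together. Let $\mathcal{L}_\beta$ be the trivial line bundle with Higgs field $-\pi i\beta/\epsilon$. Since $\iota_v\omega_I=J\iota_v\omega_K$, we have
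\[
\cA(\mathcal{L}_\beta)=d+2\pi i\,\epsilon^{-1}J\operatorname{Im}f^*\beta=d+2\pi i\,\epsilon^{-2}\iota_{v_\beta}\omega_I .
\]
By \eqref{eq:gw}, $\mathcal{P}_s$ differs negligibly from the instanton $\cA(\mathcal{L}_\beta)$.

Let $\varpi:\Gamma\to B$ be the projection, and let $\mathcal{R}$ be its set of ramification points. Their number is even, so we can fix a unitary rank one local system $\mathcal{S}$ on $\Gamma\setminus\mathcal{R}$ with monodromy $-1$ about each of them. Give $\mathbb{V}$ its harmonic metric \cite{Cor}, and put $\cH=\mathbb{V}\otimes\mathcal{S}$. Over $B^0=B\setminus(S\cup\varpi(\mathcal{R}))$, let $s_1,\dots,s_n$ be the local sheets of $\Gamma$. The \emph{semi-flat transform} of $(\Gamma,\mathbb{V})$ is the connection
\[
\cA^\Gamma=\bigoplus_{j=1}^n\mathcal{P}_{s_j}\otimes\cA(s_j^*\cH).
\]
For unitary $\mathbb{V}$ this is the Fourier-Mukai transform of \cite{LYZ}. Its self-dual curvature is negligible over compact subsets of $B^0$.

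The determinant of $\cA^\Gamma$ is trivial. Indeed, $\sum s_j=0$ by the assumption on the class of $\Gamma$. The Higgs field of $\det\varpi_*\cH$ is a holomorphic one-form on $\mathbb{P}^1$, and so vanishes. The connection on $\det\varpi_*\cH$ is flat, and the twist by $\mathcal{S}$ makes its monodromy about each branch point trivial.

\begin{lem}\label{lem:approx}
There are $SU(nr)$ connections $A_\epsilon'$ on $X$, of fixed topological type, such that $\|F^+_{A'_\epsilon}\|_*\to0$, and such that over any compact subset of $B^0$ we have $A_\epsilon'=\cA^\Gamma$ for small $\epsilon$.
\end{lem}

\begin{proof}
Fix a small $\rho>0$, and take discs about the points of $S\cup\varpi(\mathcal{R})$ which shrink with $\rho$. By transversality, $\Gamma$ avoids the nodes. So over each disc it lifts under $\exp$ to a multivalued form $\beta$. Near the boundary of the disc, $\cA^\Gamma$ differs negligibly from the lift of the harmonic bundle $\varpi_*(\mathcal{L}_\beta\otimes\cH)$, and we interpolate between the two. The unramified sheets contribute smooth harmonic bundles on the whole disc. In particular, this deals with the points of $S$.

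On the two sheets which meet at a ramification point, $\beta=\beta_0\pm\sqrt Q$. The quadratic differential $Q$ has a simple zero, because $\Gamma$ is smooth. Choose a coordinate $z=\zeta^2$ with $-\pi i\sqrt Q=\sqrt z\,dz$. In a smooth unitary frame on the $\zeta$-disc, write the harmonic bundle of $\mathbb{V}$ as $(d+a,\Psi)$. Replace it by $(d+\chi a,\chi\Psi)$, where $\chi$ is a cut-off function which is $0$ for $|\zeta|\leq\rho$ and $1$ for $|\zeta|\geq2\rho$. We take the disc large enough to contain this region.

The large Higgs field of $\mathcal{L}_\beta$ is scalar on each sheet, so it does not contribute to $\mu$. In the coordinate $z$, the error $\mu$ is $O(\rho^{-3})$ on a set of area $O(\rho^4)$. Hence, independently of $\epsilon$,
\[
\|\mu\|_{L^{5/4}(B)}\leq C\rho^{1/5}.
\]

Over $|z|<\rho^2$, the contribution of the two sheets is now $\mathcal{L}_{\beta_0}\otimes\C^r$ tensored with the rank two harmonic bundle
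\[
\theta=\epsilon^{-1}\begin{pmatrix}0&1\\ z&0\end{pmatrix}dz,\qquad H=\mathrm{diag}\big(|z|^{1/2},|z|^{-1/2}\big).
\]
Indeed, the eigenlines of this Higgs field are orthogonal, and have holonomy $-1$ on the double cover. The same Higgs field has a smooth diagonal harmonic metric of determinant one on the disc, which is exponentially close to $H$, with all derivatives, on fixed annuli; see \cite{MSWW}, \cite{Fu} and \cite[Section 3]{FZ}. We interpolate to this metric, with negligible error, and take the lift. This defines a smooth connection on $X$. Its topological type does not depend on $\rho$ or $\epsilon$.

The trivialization of $\det\cA^\Gamma$ extends over the discs. At a point of $S$, we may choose the lifts so that their sum is zero. At a branch point their sum is a period, which is removed by a gauge transformation defined over the whole disc. The parallel section of $\det\varpi_*\cH$ has winding number zero in the frames used above, since in those frames the connection form has period $O(\rho)$. We subtract the trace part of the connection in this trivialization. This changes nothing outside the discs, and it does not increase $|F^+|$.

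It remains to estimate the error due to $\mu$. Solve $-\Delta_Bw=|\mu|-\bar\mu$ with $w$ of mean zero, where $\bar\mu$ is the mean of $|\mu|$ on $B$. Then $\sup|w|+\bar\mu\leq C\|\mu\|_{L^{5/4}}$. Since $\Delta f^*w=\frac12|df|^2f^*\Delta_Bw$ and $G(-\Delta)=1-G$, we obtain
\[
G\big(|df|^2f^*|\mu|\big)\leq4\sup|w|+C\bar\mu\leq C\rho^{1/5}.
\]
By Lemma~\ref{lem:lift}, $\|F^+\|_*\leq C\rho^{1/5}+o(1)$ for fixed $\rho$. Now let $\rho\to0$ sufficiently slowly as $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branes}]
Over $B^0$, split an adjoint-valued form as $u=u^\parallel+u^\perp$, where $u^\parallel$ preserves each summand of $\cA^\Gamma$ and $u^\perp$ is off-diagonal. This splitting is parallel. On the diagonal part, the connection is the lift of $\bigoplus\operatorname{End}(s_j^*\cH)$, which has bounded geometry.

On an off-diagonal block, the restriction of the connection to a fiber is the non-trivial flat connection $\mathcal{P}_{s_i-s_j}$ plus a bounded term. The fiber has size $\epsilon$, so
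\begin{equation}\label{eq:mass}
\int_{f^{-1}(b)}|\nabla u^\perp|^2\geq c\,\epsilon^{-2}\int_{f^{-1}(b)}|u^\perp|^2,
\end{equation}
uniformly for $b$ in compact subsets of $B^0$.

We claim that $\liminf\lambda_1(A_\epsilon')>0$. Let $Q$ be the complement of fixed small discs about $S\cup\varpi(\mathcal{R})$, and argue as in Lemma~\ref{lem:gap}. By \eqref{eq:mass}, the off-diagonal parts of the eigensections tend to zero in mean over $Q$. The diagonal parts satisfy the eigenvalue equation. They converge to a non-zero flat endomorphism of $\cH$ on the interior of $\varpi^{-1}(Q)$, whose traces on the sheets sum to zero. But $\varpi^{-1}(Q)$ is connected and $\mathbb{V}$ is irreducible, so this endomorphism is a constant scalar, and hence zero. This proves the claim.

Proposition~\ref{prop:perturb} now gives instantons $A_\epsilon=A_\epsilon'+d_{A'_\epsilon}^*u$ with $\sup|u|\to0$. We must show that $u\to0$ smoothly over compact subsets of $B^0$. There $\cA^\Gamma$ has bounded geometry at the scale $\epsilon$. So Lemma~\ref{lem:interior}, after rescaling, gives $|\nabla^\ell u|=o(\epsilon^{-\ell})$ for every $\ell$.

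Since $F^+$ is diagonal and negligible, the off-diagonal part of \eqref{eq:asd} gives
\[
|\nabla^*\nabla u^\perp|\leq o(\epsilon^{-1})|\nabla u^\perp|+o(1)|u^\perp| .
\]
Pair with $\chi^2u^\perp$, where $\chi$ is a cut-off function pulled back from $B^0$, and integrate by parts. Using \eqref{eq:mass} to absorb the terms on the right, we find
\[
\|\chi u^\perp\|_{L^2}\leq C\epsilon\,\|\chi\nabla u^\perp\|_{L^2}\leq C\epsilon\,\big\||d\chi|\,u^\perp\big\|_{L^2}.
\]
Iterating with nested cut-off functions shows that $u^\perp=O(\epsilon^m)$ in $L^2$, locally over $B^0$, for every $m$. By interpolation with the derivative bounds, $u^\perp$ is negligible.

The diagonal part of \eqref{eq:asd} is then an equation for $u^\parallel$ with bounded geometry and a negligible inhomogeneous term. Lemma~\ref{lem:interior} shows that $u^\parallel\to0$ in every $C^\ell$. Hence $A_\epsilon-\cA^\Gamma\to0$ smoothly over compact subsets of $B^0$.

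Finally, suppose that $A_\epsilon$ were reducible along some sequence $\epsilon\to0$, and take parallel adjoint sections of norm one. Their $\cA^\Gamma$-derivatives tend to zero over $Q$, together with all higher derivatives. As in the proof of the claim, they converge to a non-zero flat endomorphism of total trace zero, which is impossible. So $A_\epsilon$ is irreducible for small $\epsilon$.
\end{proof}

\section{Appendix}

We record the interior estimate used in Sections~\ref{sec:existence} and~\ref{sec:branes}.

\begin{lem}\label{lem:interior}
On the unit ball $B_1\subset\mathbb{R}^4$, let $u$ be a smooth solution of
\[
\nabla^*\nabla u=\mathsf{Q}(\nabla u,\nabla u)+\mathsf{L}u+v,
\]
where $\mathsf{Q}$ is bilinear and $\mathsf{L}$ is linear. Assume that the metric is uniformly equivalent to the Euclidean metric. Assume also that the metric, the connection form, $\mathsf{Q}$ and $\mathsf{L}$ are bounded together with all their derivatives. For each $\ell$ there are $\eta,C>0$, depending only on $\ell$ and these bounds, such that if
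\[
a:=\|u\|_{C^0(B_1)}+\|v\|_{C^\ell(B_1)}\leq\eta,
\]
then $\|u\|_{C^{\ell+1}(B_{1/2})}\leq Ca$.
\end{lem}

\begin{proof}
Put $N(t)=\|u\|_{W^{2,8}(B_t)}$. For $\frac34\leq t\leq\frac78$, the Gagliardo-Nirenberg inequality gives
\[
\|\nabla u\|^2_{L^{16}(B_t)}\leq C\|u\|_{C^0}N(t).
\]
So for $\frac34\leq s<t\leq\frac78$, the interior $L^8$ estimate yields
\[
N(s)\leq C\eta\,N(t)+C(t-s)^{-2}a .
\]
Take $\eta$ so small that $C\eta\leq\frac18$, and iterate along the radii $t_j=\frac78-2^{-j-3}$. Since $N(\frac78)$ is finite, this gives $N(\frac34)\leq Ca$. By the Sobolev embedding, $u$ is bounded by $Ca$ in $C^{1,1/2}(B_{3/4})$. Differentiating the equation and applying the linear estimates $\ell$ more times gives $\|u\|_{W^{\ell+2,8}(B_{1/2})}\leq Ca$, which implies the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHS} M. F. Atiyah, N. J. Hitchin and I. M. Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A 362 (1978), 425--461.

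\bibitem{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, in Geometry and analysis on complex manifolds, World Scientific, 1994, 39--50.

\bibitem{BB} O. Biquard and P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. 140 (2004), 179--204.

\bibitem{BJ} O. Biquard and M. Jardim, \emph{Asymptotic behaviour and the moduli space of doubly-periodic instantons}, J. Eur. Math. Soc. 3 (2001), 335--375.

\bibitem{CJY} T. C. Collins, A. Jacob and S.-T. Yau, \emph{Poisson metrics on flat vector bundles over non-compact curves}, Comm. Anal. Geom. 27 (2019). Section numbers refer to the arXiv version of March 2014.

\bibitem{Cor} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988), 361--382.

\bibitem{DJ} V. Datar and A. Jacob, \emph{Hermitian-Yang-Mills connections on collapsing elliptically fibered $K3$ surfaces}, arXiv:1710.03898.

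\bibitem{DJZ} V. Datar, A. Jacob and Y. Zhang, \emph{Adiabatic limits of anti-self-dual connections on collapsed $K3$ surfaces}, J. Differential Geom. 118 (2021); arXiv:1809.08583.

\bibitem{Die} J. Dieudonn\'e, \emph{Sur les g\'en\'erateurs des groupes classiques}, Summa Brasil. Math. 3 (1955), 149--179.

\bibitem{DEL} R. Donagi, L. Ein and R. Lazarsfeld, \emph{Nilpotent cones and sheaves on $K3$ surfaces}, Contemp. Math. 207 (1997), 51--61.

\bibitem{Don1} S. K. Donaldson, \emph{Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985), 1--26.

\bibitem{Don2} S. K. Donaldson, \emph{Boundary value problems for Yang-Mills fields}, J. Geom. Phys. 8 (1992), 89--122.

\bibitem{Don3} S. K. Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. 3 (1993), 179--200.

\bibitem{FMW} R. Friedman, J. Morgan and E. Witten, \emph{Vector bundles over elliptic fibrations}, J. Algebraic Geom. 8 (1999), 279--401.

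\bibitem{Fu} J. Fu, \emph{Limiting behavior of a class of Hermitian Yang-Mills metrics, I}, Sci. China Math. 62 (2019).

\bibitem{FZ} J. Fu and D. Zhang, \emph{Limiting behavior of a class of Hermitian Yang-Mills metrics, II: exponential approximation}, arXiv:2608.29554.

\bibitem{Fuk} K. Fukaya, \emph{Multivalued Morse theory, asymptotic analysis and mirror symmetry}, Proc. Sympos. Pure Math. 73 (2005), 205--278.

\bibitem{GTZ} M. Gross, V. Tosatti and Y. Zhang, \emph{Collapsing of abelian fibered Calabi-Yau manifolds}, Duke Math. J. 162 (2013), 517--551.

\bibitem{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of $K3$ surfaces}, J. Differential Geom. 55 (2000), 475--546.

\bibitem{Hit} N. J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987), 59--126.

\bibitem{JNR} R. Jackiw, C. Nohl and C. Rebbi, \emph{Conformal properties of pseudoparticle configurations}, Phys. Rev. D 15 (1977), 1642--1646.

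\bibitem{JW} A. Jacob and T. Walpuski, \emph{Hermitian Yang-Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds}, arXiv:1603.07702.

\bibitem{Kob} S. Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem{LYZ} N. C. Leung, S.-T. Yau and E. Zaslow, \emph{From special Lagrangian to Hermitian-Yang-Mills via Fourier-Mukai transform}, Adv. Theor. Math. Phys. 4 (2000), 1319--1341.

\bibitem{MSWW} R. Mazzeo, J. Swoboda, H. Weiss and F. Witt, \emph{Ends of the moduli space of Higgs bundles}, Duke Math. J. 165 (2016), 2227--2271.

\bibitem{Moc1} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).

\bibitem{Moc2} T. Mochizuki, \emph{Asymptotic behaviour and the Nahm transform of doubly periodic instantons with square integrable curvature}, Geom. Topol. 18 (2014), 2823--2949.

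\bibitem{Moc3} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016), 1021--1073.

\bibitem{Nis} T. Nishinou, \emph{Convergence of Hermitian-Yang-Mills connections on K\"ahler surfaces and mirror symmetry}, arXiv:math/0301324.

\bibitem{SY1} R. Schoen and S.-T. Yau, \emph{Compact group actions and the topology of manifolds with nonpositive curvature}, Topology 18 (1979), 361--380.

\bibitem{SY2} R. Schoen and S.-T. Yau, \emph{Lectures on differential geometry}, International Press, 1994.

\bibitem{Simp} C. T. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B 479 (1996), 243--259.

\bibitem{Tau} C. H. Taubes, \emph{The stable topology of self-dual moduli spaces}, J. Differential Geom. 29 (1989), 163--230.

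\bibitem{Tos1} V. Tosatti, \emph{Limits of Calabi-Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. 11 (2009), 755--776.

\bibitem{Tos2} V. Tosatti, \emph{Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. 84 (2010), 427--453.

\bibitem{Uhl} K. Uhlenbeck, \emph{Removable singularities in Yang-Mills fields}, Comm. Math. Phys. 83 (1982), 11--29.

\bibitem{UY} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986), S257--S293.

\bibitem{V} C. Vafa, \emph{Extending mirror conjecture to Calabi-Yau with bundles}, Commun. Contemp. Math. 1 (1999), 65--70.

\end{thebibliography}

\end{document}
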